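\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\cC}{\mathcal C}
\newcommand{\bc}{\mathbf c}
\newcommand{\tx}{\tilde x}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Isogeny relations on arbitrary curves]{Isogeny relations on arbitrary curves in products of families of elliptic curves}
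\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E_\lambda$ and $E_\mu$ be two copies of the Legendre family. Consider a complex curve in $E_\lambda^m\times E_\mu^n$, not contained in a fiber, along which the two families are not isogenous and the points are linearly independent. We prove that it has only finitely many points at which the two elliptic curves become isogenous and the $m+n$ points become dependent. Ferrigno proved this for curves over $\Qb$ satisfying a condition on the degrees of the $j$-invariants. We deduce the Zilber--Pink conjecture for all curves over $\Qb$ in $E_\lambda^m\times E_\mu^n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix positive integers $m$ and $n$. Let $E_\lambda\to Y(2)=\mathbb A^1\setminus\{0,1\}$ be the Legendre family $Y^2=X(X-1)(X-\lambda)$, let $E_\mu$ be a second copy of it, and form the product of fibered powers
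\[\pi:E_\lambda^m\times E_\mu^n\longrightarrow Y(2)\times Y(2).\]
A point $\bc$ of an irreducible curve $\cC$ in the total space consists of parameters $\lambda(\bc),\mu(\bc)$, points $P_1(\bc),\dots,P_m(\bc)$ of $E_{\lambda(\bc)}$, and points $Q_1(\bc),\dots,Q_n(\bc)$ of $E_{\mu(\bc)}$. We write $R_1,R_2$ for the endomorphism rings of the geometric generic fibers of the two families over $\cC$. We call $\bc$ \emph{exceptional} if there are an isogeny $\phi:E_{\mu(\bc)}\to E_{\lambda(\bc)}$ and $a_1,\dots,a_{m+n}\in\End(E_{\lambda(\bc)})$, not all zero, with
\[a_1P_1(\bc)+\dots+a_mP_m(\bc)+a_{m+1}\phi(Q_1(\bc))+\dots+a_{m+n}\phi(Q_n(\bc))=O.\]

Ferrigno \cite[Theorem 1.1]{Fer} proved the following theorem under two further assumptions: that $\cC$ is defined over $\Qb$, and that it is \emph{asymmetric}, meaning that $j(E_\lambda)$ and $j(E_\mu)$ have different degrees on $\cC$. He expected asymmetry to be unnecessary. We remove both assumptions.

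\begin{theorem}\label{main}
Let $\cC\subseteq E_\lambda^m\times E_\mu^n$ be an irreducible curve over $\C$ that does not lie in a fiber of $\pi$. Assume that $E_\lambda$ and $E_\mu$ are not generically isogenous on $\cC$, that $P_1,\dots,P_m$ are generically independent over $R_1$, and that $Q_1,\dots,Q_n$ are generically independent over $R_2$. Then $\cC$ has only finitely many exceptional points.
\end{theorem}

The special subvarieties of $E_\lambda^m\times E_\mu^n$ are the components of subgroup schemes over special subvarieties of $Y(2)^2$. Together with work of Andr\'e \cite{And98}, Barroero--Capuano \cite{BC20}, Barroero \cite{Bar19} and Habegger--Pila \cite{HP16}, the theorem gives the Zilber--Pink conjecture for curves in this variety.

\begin{corollary}\label{ZP}
An irreducible curve over $\Qb$ in $E_\lambda^m\times E_\mu^n$ that lies in no proper special subvariety meets the union of the special subvarieties of codimension at least $2$ in a finite set.
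\end{corollary}

In \cite{Fer}, as in \cite{HP12}, asymmetry is needed for Habegger's height bound \cite{Hab10}. For curves in $Y(1)^n$ it was replaced by a boundary condition by Daw and Orr \cite{DO25}, and Papas \cite{Pap26} has now settled all curves in $Y(1)^3$, building on work of OpenAI on curves in $\mathcal A_2$ (see \cite{OAI}). These results on $Y(1)^n$ use two isogenies at the same point, whereas an exceptional point has only one. Linear relations in CM fibers of general abelian schemes are treated in \cite{Fer26}.\footnote{A version of \cite{Smi26} lists a December 2026 preprint of OpenAI entitled \emph{Effective Zilber--Pink for mixed Shimura varieties}. We have not had access to it, cannot compare it with our results, and do not use it.}

There are three cases:
\begin{itemize}
\item[(i)] $\cC$ is defined over $\Qb$ and $\lambda,\mu$ are both non-constant;
\item[(ii)] $\cC$ is defined over $\Qb$ and one of $\lambda,\mu$ is constant;
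\item[(iii)] $\cC$ is not defined over $\Qb$.
\end{itemize}
Curves of type (ii) are asymmetric, so they are covered by \cite{Fer}. Case (iii) will follow from the other two by specialization. We now sketch case (i). Let $D$ be the degree of an exceptional point and $N$ the degree of its cyclic isogeny. The Pila--Zannier method, applied as in \cite{Fer}, disposes of the points with $N$ bounded by a fixed power of $D$. So we may assume $D=N^{o(1)}$.

We first show that a non-CM point of $X_0(N)$ of such small degree is, up to a small isogeny, Galois conjugate to its Fricke image. This comes from testing its trace against the approximate functional equation for $L(f,1)$. The use of rank zero quotients goes back to Mazur and Merel \cite{Mer96}, and Parent \cite{Par18} combined them with Mumford's gap principle \cite{Mum65} to bound heights of quadratic points. We need Mumford's inequality with a sharp error term, and also an inequality in the opposite direction. We prove the latter by a variant of the $G$-function method of Bombieri and Andr\'e \cite{Bom81,And89}, applied to pairs of points. Pairs of conjugate points also occur in \cite{Pap26}.

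Conjugating the linear relation then produces a second, independent relation. With two relations we can bound $D$ by a $p$-adic argument. Its ordinary part follows the ideas of Raynaud, Coleman and Buium \cite{Ray83,Col87,Bui96}, which Dogra and Pandit \cite{DP26} recently applied to the Zilber--Pink conjecture for curves in a fixed abelian variety. The second relation is what controls the supersingular residue discs. Finally, a theorem of Cadoret and Tamagawa \cite{CT13} gives finiteness in bounded degree.

\begin{remark}
The last step is ineffective. Also, we do not prove Habegger's conjectural height bound for all points of a curve with isogenous coordinates: the linear relation is essential to our argument.
\end{remark}

Implied constants in Section \ref{sec:main} and Subsections \ref{ss:mod} and \ref{ss:fricke} are absolute, apart from a dependence on $\eps$. Elsewhere they may depend on the curve, and subscripts indicate further dependence.

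\section{Preliminaries}

\subsection{Isogenies and modular curves}\label{ss:mod}
Points of $Y_0(N)$ are pairs $x=(E,G)$ with $G$ cyclic of order $N$. The map $j:X_0(N)\to\mathbb P^1$ has degree $\psi(N)\ge N$, the Fricke involution is $w_N(E,G)=(E/G,E[N]/G)$, and $\Phi_N$ is the modular polynomial.

Let $\mathcal R$ be the order of integer $2\times2$ matrices with lower left entry divisible by $N$. Its elements of determinant $\nu$ define a correspondence over $\Q$,
\[T(\nu)(E,G)=\sum(E/A,G').\]
Here $A$ runs over the subgroups of order $\nu$, and $G'$ over the cyclic subgroups of order $N$ containing the image of $G$. Sorting by $d=\#(A\cap G)$ gives
\[\deg T(\nu)\le\sum_{d\mid\nu}\psi(d)\sigma_1(\nu/d)\ll\nu^{1+\eps}.\]
For a divisor $Z$, let $[Z]$ be the class of $Z-(\deg Z)\infty$ in $J_0(N)(\Qb)\otimes\R$. By the Manin--Drinfeld theorem, fibers of $j$ have class zero and $Z\mapsto[Z]$ commutes with $T(\nu)$ and $w_N$. For the N\'eron--Tate pairing $\langle\ ,\ \rangle$, the operator $T(\nu)$ is self-adjoint of norm at most $\deg T(\nu)$.

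\begin{lemma}\label{afe}
For $z\in J_0(N)(\Q)\otimes\R$ and $K>0$,
\[\sum_{\nu\ge1}\frac{e^{-2\pi\nu/K}}{\nu}\langle T(\nu)z,z\rangle=\sum_{\nu\ge1}\frac{e^{-2\pi\nu K/N}}{\nu}\langle w_NT(\nu)z,z\rangle .\]
\end{lemma}
\begin{proof}
Let $F$ and $F^*$ be the $q$-series with coefficients $\langle T(\nu)z,z\rangle$ and $\langle w_NT(\nu)z,z\rangle$. The $T(\nu)$ are the special divisors of the even lattice $(\mathcal R,\det)$. This lattice has signature $(2,2)$, level $N$, discriminant $N^2$ and dual $N^{-1}\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)\mathcal R$. By Kudla--Millson \cite{KuM90}, the generating series of the actions of the special divisors on $H^1(X_0(N))$ transforms like the theta series of the lattice, in weight $2$. Thus $F\in S_2(\Gamma_0(N))$, and the theta inversion formula reads
\[F(-1/N\tau)=N\tau^2F^*(\tau).\]

For $l$ prime to $N$, $T(l)$ is the usual Hecke operator and $T(l)T(\nu)=\sum_{d\mid(l,\nu)}d\,T(l\nu/d^2)$. Hence $F$ is a combination of forms $f(d\tau)$, where the $f$ are newforms whose eigenvalues occur in $J_0(N)(\Q)\otimes\R$. The abelian variety of a newform with $L(f,1)\ne0$ has rank zero over $\Q$ \cite{KL89}. So all these $f$ have $L(f,1)=0$, and $\int_0^\infty F(iy)\,dy=0$. Split the integral at $y=1/K$ and apply the inversion formula to the lower part.
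\end{proof}

\subsection{Uniformization}\label{ss:unif}
From now until Section \ref{sec:proof}, $C$ is a smooth geometrically irreducible curve over a number field $k$, with non-constant maps $\lambda,\mu:C\to Y(2)$. We take $C$ to be the whole locus of its smooth completion where $\lambda,\mu\notin\{0,1,\infty\}$. The two pull-backs $E_1,E_2$ of the Legendre family, with invariants $j_1,j_2$, are assumed not generically isogenous. They carry independent sections $P_1,\dots,P_m$ and $Q_1,\dots,Q_n$.

We recall a fact about finitely many elliptic schemes over a complex curve \cite[\S4.4]{Del71}. The identity component of the Zariski closure of the monodromy on their $H^1$ is a product of copies of $\SL_2$, one for each non-isotrivial isogeny class. Between non-isotrivial schemes, the homomorphisms invariant under this group are complex multiples of isogenies. By strong approximation \cite{Nor87}, the monodromy of $E_1\times E_2$ therefore has open closure in $\SL_2(\widehat\Z)^2$.

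Locally on $C(\C)$ write $E_i=\C/(\Z+\Z\tau_i)$, and let $z_i$ and $z'_j$ be logarithms of $P_i$ and $Q_j$. The density of the monodromy and \cite[Theorem 3]{And92} give the following; see also \cite[\S2]{BC17}.

\begin{lemma}\label{trans}
The functions $\tau_1,\tau_2$ are algebraically independent. The $m+n$ logarithms are algebraically independent over the field generated by $\C(C)$ and the periods of $E_1$ and $E_2$.
\end{lemma}

Exceptional points lie over modular curves, so they are algebraic. Only finitely many have CM \cite{And98}, and we discard these. At any other exceptional point $\bc$, the group $\Hom(E_{2,\bc},E_{1,\bc})$ is generated by a cyclic isogeny $\phi$, and the relation becomes
\begin{equation}\label{rel}
P(\bc)=\phi(Q(\bc)),\qquad P=\sum a_iP_i,\quad Q=\sum b_jQ_j,\quad 0\neq(\mathbf a,\mathbf b)\in\Z^{m+n}.
\end{equation}
We put $N(\bc)=\deg\phi$ and $D(\bc)=[k(\bc):\Q]$.

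\subsection{Heights}
We write $h$ for the absolute logarithmic Weil height, and $h(\bc)=h(j_1(\bc))$. For $x\in Y_0(N)(\Qb)$ we put $h(x)=h(j(x))$. If $x$ is a non-CM point of degree $D$, the isogeny estimate \cite[Th\'eor\`eme 1.4]{GR14} gives
\begin{equation}\label{isog}
N\ll D^2(1+h(x)+\log D)^2.
\end{equation}
If $E$ and $E'$ are linked by an isogeny of degree $\nu$, then \cite{Paz19}
\begin{equation}\label{paz}
|h(j(E))-h(j(E'))|\ll1+\log\nu.
\end{equation}
The degree and logarithmic height of $\Phi_\nu$ are $O(\nu^2)$. We use the arithmetic B\'ezout theorem \cite{BGS94} only in a crude form: in a fixed dimension, the components of an intersection have degree and height polynomially bounded in terms of those of the varieties intersected.

\section{O-minimality and definable sets}

\begin{proposition}\label{count}
For every $A>0$, only finitely many exceptional points satisfy $N(\bc)\le(2D(\bc))^A$.
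\end{proposition}
\begin{proof}
We follow \cite{Fer}. Write $N,D$ for $N(\bc),D(\bc)$. Since $\Phi_N(j_1,j_2)$ vanishes at $\bc$ but not identically, $h(\bc)\ll N^2$. By Northcott's theorem it suffices to bound $D$.

The points $P_i(\bc)$ and $\phi(Q_j(\bc))$ have degree $O(D)$ and N\'eron--Tate height $O(N^3)$. By Masser's theorem \cite[Lemma 6.1]{BC16}, dependent points satisfy a relation whose coefficients are polynomially bounded in their degree, their heights and $h(\lambda)$. So we may take $\mathbf a,\mathbf b$ in \eqref{rel} of size $(2D)^{O_A(1)}$.

Choose $\tau_1,\tau_2$ in a standard fundamental domain for $\Gamma(2)$, and logarithms with Betti coordinates in $[0,1)$. These are then functions on $C(\C)$ definable in $\R_{\mathrm{an,exp}}$ \cite{PS04}. At each conjugate of $\bc$ over $k$ we have
\begin{equation}\label{sys}
(\gamma_3\tau_1+\gamma_4)\tau_2=\gamma_1\tau_1+\gamma_2,\qquad
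\sum a_iz_i-(\gamma_3\tau_1+\gamma_4)\sum b_jz'_j=\xi_1+\xi_2\tau_1,
\end{equation}
with integers $\gamma_i,\xi_i$ and $\gamma_1\gamma_4\ne\gamma_2\gamma_3$. The $\gamma_i$ are $(2N)^{O(1)}$ by \cite[Lemma 5.2]{HP12}. Taking Betti coordinates shows that the $\xi_i$ are $(2D)^{O_A(1)}$.

Now let the parameters $\mathbf a,\mathbf b,\gamma,\xi$ be real, keeping the two non-vanishing conditions. This gives a definable set. Suppose that more than $c_\eps T^\eps$ points of $C(\C)$ satisfy \eqref{sys} with integer parameters bounded by $T$. Then \cite[Corollary 7.2]{HP16} provides a real analytic arc of solutions along which the parameters are semialgebraic and the point of $C$ is non-constant. On this arc the parameters generate a field of transcendence degree at most $1$ over $\C$. Over that field, \eqref{sys} shows that the $m+n+2$ functions $\tau_1,\tau_2,z_i,z'_j$ have transcendence degree at most $m+n$. So they are algebraically dependent over $\C$, contrary to Lemma \ref{trans}. Hence $D\ll_\eps D^{O_A(\eps)}$, and $D$ is bounded.
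\end{proof}

\section{The main estimate}\label{sec:main}

This section concerns only the curve $X_0(N)$ over $\Q$.

\begin{proposition}\label{pairing}
There is an absolute $\delta\in(0,\frac12)$ with the following property for all large $N$. Let $Z,Z'$ be non-CM closed points of $Y_0(N)$, of degrees $D,D'$ and heights $h,h'$.
\begin{enumerate}
\item If $Z\ne Z'$, then $\langle[Z],[Z']\rangle\le O\bigl(DD'(h+h'+\log N)/N\bigr)$.
\item If $h\ge N^{1/3}$ and $h'\le2h$, then
\[\langle[Z],[Z']\rangle\ge-DD'hN^{-\delta},\qquad\langle[Z],[Z]\rangle\ge\tfrac16Dh-D^2hN^{-\delta}.\]
\end{enumerate}
\end{proposition}

\subsection{Analytic discs}
Let $\widetilde Y$ be the curve of triples $\tx=(\lambda_1,\lambda_2,\phi)$, where $\phi:E_{\lambda_1}\to E_{\lambda_2}$ is cyclic of degree $N$. It is finite \'etale over $Y(2)$ through $\lambda_1$, and it has degree $72$ over $Y_0(N)$. We write $x$ for the image of $\tx$. Let $B(\tx)$ be the matrix of $\phi^*$ on de Rham cohomology in the bases $dX/Y$, $X\,dX/Y$.

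At a place $v$, call $\tx$ \emph{reduced} if $|\lambda_1|,|\lambda_2|\le1$, or $|\lambda_1|,|\lambda_2|<2$ when $v$ is archimedean. Every point of $Y_0(N)$ has a reduced lift. For a large absolute constant $c_0$ put
\[r_p=|2N|_p^{c_0},\qquad r_\infty=(2N)^{-c_0},\qquad\text{so that}\quad\sum_v\log(1/r_v)\ll\log N.\]

\begin{lemma}\label{disc}
For algebraic $\tx$, the entries of $B(\tx)$ have height $O(h(x)+\log N)$. If $\tx$ is reduced at $v$, then $t\mapsto\lambda_1+\lambda_1(1-\lambda_1)t$ lifts to an analytic map $s:\{|t|<r_v\}\to\widetilde Y$ with $s(0)=\tx$. Define $u(t)$ by
\[\lambda_2(s(t))=\lambda_2+\lambda_2(1-\lambda_2)\,t\,u(t).\]
Then $u(t)$ and the entries of $B(s(t))$ are bounded by $1/r_v$.
\end{lemma}
\begin{proof}
Let $\phi^*(dX/Y)=\alpha\,dX/Y$. For $i=0,1$, let $S_i$ be the sum of $X(T)$ over the points with $\phi(T)=(i,0)$. Comparing poles gives
\[X\circ\phi=\alpha^{-2}\Bigl(\sum_{T\in\ker\phi}X(\,\cdot+T)-S_0\Bigr).\]
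Hence $\alpha^2=S_1-S_0$, and the entries of $B$ are $\alpha$, $N/\alpha$, $-S_0/\alpha$ and $0$. A non-zero point killed by $2N$ has $|X(T)|\le|2N|^{-2}\max(1,|\lambda_1|)$ at finite places, and $|X(T)|\ll N^2\max(1,|\lambda_1|)$ at infinity. Apply this to $\phi$ and to its dual, whose multiplier is $N/\alpha$. This gives both bounds for $B$.

Let $v$ be finite. On a disc $|t|<|2|^{O(1)}$ the family has a smooth Weierstrass model if $|j(x)|\le1$, and it is a Tate curve otherwise. Shrinking the radius by $|2N|^2$ makes the $2N$-torsion constant. In the first case this follows from Newton's lemma. In the second it follows by extracting a root of the unit $q(t)/q(0)$. A further factor $|4|$ gives the square root $\alpha$, and so the lift $s$. The function $\lambda_2(s(t))$ omits $0$ and $1$, so $|tu(t)|<1$. The Schwarz lemma then bounds $u$.

At infinity the lift exists because the disc is simply connected. Choose $\tau_i$ in the standard fundamental domain with $j(\tau_i)=j(E_{\lambda_i})$. Near these points, $|d\lambda_i|\asymp|\lambda_i(1-\lambda_i)\,d\tau_i|$. The isogeny induces a local hyperbolic isometry $\tau_1\mapsto\tau_2$, and $\operatorname{Im}\tau_2\le N\operatorname{Im}\tau_1$. So $u(t)\ll N$.
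\end{proof}

\subsection{Two points are rarely close}
Let $\tx,\tx'$ be points of $\widetilde Y$ over a number field $K$, with $\lambda_1'\ne\lambda_1$. For a place $v$ of $K$, put $\ell_v=\log(r_v/|t|_v)$ if $\tx$ is reduced at $v$ and $\tx'=s(t)$ with $|t|_v<r_v$. Put $\ell_v=0$ otherwise, and let
\[\ell(\tx,\tx')=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}\,\ell_v .\]

\begin{lemma}\label{gcd}
There is an absolute $\delta>0$ such that $\ell(\tx,\tx')\le h(x)N^{-\delta}$ whenever $N$ is large, $x$ is non-CM, $h(x)\ge N^{1/3}$ and $h(x')\le2h(x)$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such pairs with $N\to\infty$ and $\ell=\ell(\tx,\tx')\ge hN^{-o(1)}$, where $h=h(x)$. Call a quantity \emph{small} if it is at most $N^{o(1)}$. Call a polynomial or a variety over $\Q$ small if its degree and logarithmic height are small.

Define $t,u$ by $\lambda'_1=\lambda_1+\lambda_1(1-\lambda_1)t$ and $\lambda'_2=\lambda_2+\lambda_2(1-\lambda_2)tu$. The point
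\[\xi=(t,u,\lambda_1,\lambda_2,B,B')\in\mathbb A^{12},\qquad B=B(\tx),\quad B'=B(\tx'),\]
has height $O(h)$. We use the same letters for the coordinates of $\mathbb A^{12}$.

Let $\Pi(\lambda,t)$ be the matrix of Gauss--Manin parallel transport from $\lambda$ to $\lambda+\lambda(1-\lambda)t$. The connection matrix multiplied by $\lambda(1-\lambda)$ is polynomial. So the coefficient of $t^i$ in $\Pi$ is a matrix over $\Q[\lambda]$ of degree $O(i)$ and height $i^{O(1)}$. Set
\[\mathbf f=\Pi(\lambda_1,t)B-B'\,\Pi(\lambda_2,tu).\]
The coefficient of $t^i$ in $\mathbf f$ has degree at most $c_1(i+1)$, for an absolute integer $c_1$. A family of isogenies acts horizontally. Hence $\mathbf f$ vanishes, as a power series in $t$, along every disc $(t,u(t),\lambda_1,\lambda_2,B,B(s(t)))$ given by Lemma \ref{disc}.

\emph{Step 1: a minimal variety.} Passing to a subsequence, choose small $\Q$-irreducible varieties $V\ni\xi$ of the least possible dimension $\rho$. Let $\Delta=\deg V$. By arithmetic B\'ezout and minimality, a small polynomial that does not vanish on $V$ does not vanish at $\xi$.

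The function $\lambda_1$ is non-constant on the geometric components of $V$, since otherwise $h$ would be small. So $\rho\ge1$. No $\Phi_\nu(j(E_{\lambda_1}),j(E_{\lambda_2}))$ vanishes on $V$. For $\nu\ne N$ this is because it is non-zero at $\xi$. For $\nu=N$ it is because a curve that is the image of $V$ in $Y(1)^2$ has degree $O(\Delta)$.

\emph{Step 2: a multiplicity estimate.} Let $\mathcal A$ be the normalization of $\Q[V]$, and let $\mathfrak q$ be a height one prime of $\mathcal A$ containing $t$. We claim that some entry of $\mathbf f$ has order $O(\Delta^2)$ at $\mathfrak q$.

Cut $V_\C$ by a very general linear space of codimension $\rho-1$, and normalize. We obtain an irreducible curve $\Gamma$ of degree at most $\Delta$ with a point $o$ on the divisor of $\mathfrak q$. On $\Gamma$ the functions $t,\det B,\det B'$ are non-zero, and $\lambda_1,\lambda_2,\lambda_1',\lambda_2'$ define four elliptic schemes. The first is non-isotrivial and is not isogenous to the second. Near $o$ the series $\Pi(\lambda_1,t)$ and $\Pi(\lambda_2,tu)$ converge. They define flat isomorphisms $\gamma_i:H^1(E_{\lambda_i})\to H^1(E_{\lambda_i'})$.

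Suppose that $\gamma_1B=B'\gamma_2$ identically. Let $g$ belong to the algebraic monodromy group, acting on the four spaces by $g_1,g_2,g_1',g_2'$. Analytic continuation gives
\[g_1'\gamma_1g_1^{-1}B=B'g_2'\gamma_2g_2^{-1}.\]
Take $g$ in the factor $\SL_2$ that acts non-trivially on $H^1(E_{\lambda_1})$. Then $g_2=1$, and so
\[g_1'=(B'g_2'B'^{-1})(\gamma_1g_1\gamma_1^{-1}).\]
If a product of two homomorphisms is a homomorphism, their images commute. The second factor maps onto $\SL_2$, so the first is trivial. Thus $\gamma_1$ is equivariant, and by Subsection \ref{ss:unif} it is a multiple of an isogeny. It therefore preserves the Hodge filtration. So transport from $\lambda_1$ to $\lambda_1'$ does not change the period ratio, which forces $\lambda_1'=\lambda_1$. This contradicts $t\ne0$.

Hence some entry of $\mathbf f$ is non-zero on $\Gamma$. Its analytic continuations span a space of dimension at most $8$. They are holomorphic outside $O(\Delta)$ points. At those points they have moderate growth, with orders of growth summing to $O(\Delta)$. The genus of $\Gamma$ is at most $\Delta^2$. Fuchs' relation for the Wronskian of this space (compare \cite{BB85}) now bounds the order at $o$ by $O(\Delta^2)$. This proves the claim.

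There are at most $\Delta$ primes $\mathfrak q$. So some linear combination $f$ of the entries of $\mathbf f$, with small integer coefficients, has order at most $e$ at all of them, where $1\le e\ll\Delta^2$. Since $\mathcal A$ is normal, for $b\in\mathcal A$ we have
\begin{equation}\label{ker}
bf\equiv0\pmod{t^{l+e}\mathcal A}\quad\Longrightarrow\quad b\in t^l\mathcal A.
\end{equation}

\emph{Step 3: an auxiliary polynomial.} Let $\kappa=\lceil(1+h/\ell)\log N\rceil$. Let $d$ be a large constant multiple of $\kappa^{\rho}e\Delta$, and let $M=\kappa d$. All three numbers are small.

Let $F(i,l)\subseteq\mathcal A/t^l\mathcal A$ be spanned by the elements $t^jb$, where $j<l$ and $b$ is a polynomial of degree at most $i+c_1j$. Its dimension $\varphi(i,l)$ is non-decreasing in both variables. It is $O(\Delta(i+l)^\rho)$, by the standard bound for Hilbert functions \cite{Cha89}. Start at $(M,M)$ and take $\lfloor M/e\rfloor$ steps of size $(c_1,e)$. Some step satisfies
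\[\varphi(i+c_1,l+e)-\varphi(i,l)\ll e\Delta M^{\rho-1}.\]
Multiplication by $f$ maps $F(i,l+e)$ to $F(i+c_1,l+e)$. By \eqref{ker} its rank is at least $\varphi(i,l)$, so its cokernel has dimension $O(e\Delta M^{\rho-1})$. The polynomials of degree at most $d$ span a subspace of $\Q[V]$ of dimension at least $d^\rho/\rho!$, which is larger. Thus there is a polynomial $a$ of degree at most $d$, non-zero on $V$, with
\[a=bf_{<M}+t^M\beta,\qquad\deg b\ll M,\quad\beta\in\mathcal A.\]
Here $f_{<M}$ is the truncation of $f$ modulo $t^M$.

We now remove the normalization and control heights. After a small linear change of coordinates, $V$ is finite of degree $\Delta$ over the space of the first $\rho$ coordinates $y$. It is also birational to a hypersurface $P(y,z)=0$, with $P$ monic in $z$. On $V$ each coordinate equals $R_i(y,z)/P_z(y,z)$, where $P_z=\partial P/\partial z$. The polynomials $P,R_i$ are read off from the Chow form, so they are small.

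Along every divisor at infinity, $t$ vanishes to order at most $\Delta$. So $\beta$ has poles there bounded by $O(M\Delta)$ times the hyperplane at infinity. By Euler's trace formula, $P_z\beta$ is a polynomial of degree $O(M\Delta)$. Multiplying by $P_z$, we obtain polynomials $a_1,b_1,b_2$ with
\[a_1-b_1f_{<M}-t^Mb_2\in I(V),\qquad a_1\notin I(V),\qquad\deg a_1\le2d,\quad\deg b_i\ll M\Delta.\]
Substitute $R_i/P_z$ for the coordinates, clear denominators and reduce modulo $P$. The first condition becomes a small system of linear equations with coefficients of small height. By Cramer's rule its solution space has a basis of small height. One basis vector has $a_1\notin I(V)$. So we may take $a_1,b_1,b_2$ small.

\emph{Step 4: the product formula.} By Step 1, $a_1(\xi)\ne0$. This number is also the value at $\xi$ of the small polynomial $b_1f_{<M}+t^Mb_2$, which vanishes to order $M$ at the center of each disc. At the places with $\ell_v>0$, estimate the value by the Schwarz lemma and Lemma \ref{disc}. At the other places, estimate $a_1(\xi)$ trivially. The product formula gives
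\[M\ell\ll dh+N^{o(1)}\ll dh.\]
But $M\ell\ge dh\log N$. This is a contradiction.
\end{proof}

\subsection{Local heights}
On $Y(1)$ put $g^1_p(j,j')=\log^+|j|_p+\log^+|j'|_p-\log|j-j'|_p$, and let $g^1_\infty$ be the hyperbolic Green function. The latter is $-\log|j-j'|+O(1+\log^+|j|+\log^+|j'|)$.

For a place $v$ of $\Q$, let $g_v$ be the symmetric Green function on $Y_0(N)$ determined by two properties. Its bilinear extension to divisors of degree zero is N\'eron's local symbol, with singularity $-\log|\cdot|_v$. And it satisfies
\begin{equation}\label{push}
g_v(x,j^*j')=g_v^1(j(x),j').
\end{equation}
See \cite{Gro86,Zha93}. For $v=\infty$ it is the hyperbolic Green function of $Y_0(N)$. Representing $[Z]$ and $[Z']$ with the help of fibers of $j$, we get for $Z\ne Z'$
\begin{equation}\label{global}
\langle[Z],[Z']\rangle=-\sum_vg_v(Z,Z')+O\bigl(DD'(1+h+h')/N\bigr).
\end{equation}
The same formula holds for $Z=Z'$ if $g_v(Z,Z)$ is taken to mean
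\begin{equation}\label{self}
\sum_{x\in Z}\ \lim_{y\to x}\bigl(g_v(y,Z)+\log|\lambda(y)-\lambda(x)|_v\bigr),
\end{equation}
averaged over the six Legendre parameters $\lambda$ near $x$. This follows by moving $Z$ by a principal divisor and using the product formula.

For $x=(E,G)$, let $G_d\subseteq G$ be the subgroup of order $d$, and put
\[\kappa_v(x)=N^{-1/2}\sum_{d\mid N}\log^+|j(E/G_d)|_v,\qquad e_v(x,x')=\log(1/r_v)+\kappa_v(x)+\kappa_v(x').\]
By \eqref{paz},
\begin{equation}\label{err}
\sum_ve_v(Z,Z')\ll DD'\bigl(\log N+N^{-1/3}(h+h')\bigr).
\end{equation}
The function $\kappa_v$ bounds the proximity to the cusps. Indeed, let $E$ be uniformized with parameter $q$, and let $d=\#(G\cap\mu_N)$. The corresponding cusp has width $a=N/\gcd(N,d^2)$, so $ad\ge\sqrt N$. Also $E/G_d$ has parameter $q^d$. Therefore
\begin{equation}\label{cusp}
a^{-1}\log|1/q|_v\le\kappa_v(x),
\end{equation}
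up to an additive $O(1)$ when $v=\infty$.

Fix a reduced lift of $x$ at $v$. Let $L_v(x,x')$ be the sum of $\log(r_v/|t|)$ over the at most six $t$ for which $s(t)$ lies above $x'$.

\begin{lemma}\label{green}
If $x\in Y_0(N)(\Qb_v)$ is not in $Z'$, then
\[-O\bigl(e_v(x,Z')/N\bigr)\le g_v(x,Z')\le L_v(x,Z')+O\bigl(e_v(x,Z')\bigr).\]
\end{lemma}
\begin{proof}
Write $\psi=\psi(N)$.

\emph{The archimedean place.} We have $g_\infty=2\pi\int_0^\infty(K_T-3/\pi\psi)\,dT$, where $K_T>0$ is the heat kernel. Represent $x$ by a point $\tau$ of the standard fundamental domain and a level structure, and let $a$ be the width of the corresponding cusp. A hyperbolic unit ball contains $O(1+\operatorname{Im}\tau/a)$ points representing $x$. By \eqref{cusp} this is $O(1+\kappa_\infty(x))$. Hence $K_1(x,x)\ll1+\kappa_\infty(x)$, and Selberg's spectral gap gives
\[|K_T(x,x')-3/\pi\psi|\ll e^{-3T/16}(1+\kappa_\infty(x)+\kappa_\infty(x'))\qquad(T\ge1).\]
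For the lower bound, use positivity of $K_T$ for $T$ up to a large multiple of $\log(N(1+\kappa_\infty(x)+\kappa_\infty(x')))$, and use this estimate afterwards.

For the upper bound, use the estimate for all $T\ge1$. The integral over $T\le1$ is
\[\sum_{\tau'}\log^+\frac1{\operatorname{dist}(\tau,\tau')}+O(e_\infty(x,x')),\]
where $\tau'$ runs over the points representing $x'$. If $\operatorname{Im}\tau$ is large, the contributing $\tau'$ differ by multiples of $a$. Otherwise there are $O(1)$ of them. So those with $|\tau-\tau'|\ge\frac12$ contribute $O(\operatorname{Im}\tau/a+\log(2\operatorname{Im}\tau))=O(e_\infty)$. Each of the $O(1)$ others contributes $\log^+(1/|\tau-\tau'|)+O(e_\infty)$. If $|\tau-\tau'|$ is at most a small multiple of $r_\infty$, then $\tau'$ corresponds to a point $s(t)$ with $|t|\asymp|\tau-\tau'|$. This gives the upper bound.

\emph{The lower bound at $p$.} Let $p^k\|N$. We show that
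\begin{equation}\label{low}
g_p(x,Z'')\ge-c_p\deg Z'',\qquad c_p\ll k\log p/\psi,
\end{equation}
for every effective divisor $Z''$ over $\Q_p$. We may replace $x$ by its Galois orbit. If $k=0$, then $g_p$ is the intersection multiplicity on the smooth model, so it is non-negative.

Let $k\ge1$. Pull back to a connected cover $X'$, of degree $d'$ say, obtained by adding a fine full level structure prime to $p$. It has a regular model over $W(\Fb)$ whose special fiber is $F_0+\dots+F_k$, each $F_i$ having irreducible support. At a supersingular point the $F_i$ have the equations
\[X-Y^{p^k},\qquad(X^{p^{i-1}}-Y^{p^{k-i-1}})^{p-1}\quad(0<i<k),\qquad X^{p^k}-Y,\]
by \cite[Theorem 13.4.7]{KM85}. So consecutive $F_i$ meet there with multiplicity at least $p^{k-1}/4$. There are $(p-1)d'\psi/(12\psi(p^k))$ supersingular points. Hence $F_i\cdot F_{i+1}\gg d'\psi$.

The dual graph with conductances $F_i\cdot F_j$ therefore has all effective resistances $O(k/(d'\psi))$. The Green function of two effective divisors on $X'$ is a non-negative horizontal intersection number plus a vertical correction. The correction is at most $\log p$ times the product of the two degrees times the largest resistance, in absolute value. Pulling back multiplies $g_p$ and both degrees by $d'$. This gives \eqref{low}.

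\emph{The upper bound at $p$.} By continuity we may assume $j(x)\notin j(Z')$. Put $Z''=j^*j_*Z'-Z'$. Let $\varphi$ be an analytic map from the open unit disc to $X_0(N)$ with $\varphi(0)=x$, such that $j\circ\varphi$ stays in one residue class. Then $g_p(\varphi(\cdot),Z'')$ is harmonic away from $\varphi^*Z''$. So \eqref{low} and Jensen's formula give
\[g_p(x,Z'')\ge\sum_{\zeta\in\varphi^*Z''}\log|1/\zeta|-\psi c_pD'.\]
By \eqref{push},
\begin{equation}\label{up}
g_p(x,Z')\le\Bigl(g^1_p(j(x),j_*Z')-\sum_{\zeta\in\varphi^*j^*j_*Z'}\log|1/\zeta|\Bigr)+\sum_{\zeta\in\varphi^*Z'}\log|1/\zeta|+\psi c_pD'.
\end{equation}

Suppose $|j(x)|\le1$. Take for $\varphi$ the rescaled disc $s$. The identity
\[j-j'=2^8\lambda^{-2}(1-\lambda)^{-2}\prod(\lambda-\lambda'),\]
where $\lambda'$ runs over the Legendre parameters of $j'$, shows that the bracket in \eqref{up} is $O(D'\log(1/r_p))$. The next sum is $L_p(x,Z')$, as required.

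Suppose $|j(x)|>1$. By Tate uniformization, $x$ lies in an open unit disc around a cusp, with a coordinate $\theta$ such that $\theta^a=q$. Take this disc, centered at $x$. Here $g_p^1=-\log|q-q'|$, so the bracket vanishes. A point $x'\in Z'$ in the disc contributes
\[-\log|\theta-\theta'|\le\kappa_p(x)+\log^+\bigl(1/|\theta'/\theta-1|\bigr),\]
by \eqref{cusp}. If $|\theta'/\theta-1|<r_p^2$, the expansion $\lambda=16q^{1/2}+\cdots$ gives $t$ with $|t|\le|2|^{-1}|\theta'/\theta-1|$ and $q(s(t))=\theta'^a$. Then $\theta(s(t))$ and $\theta'$ are $a$-th roots of the same number. They are closer together than two distinct such roots can be, so $s(t)$ lies above $x'$. In all cases the contribution of $x'$ is at most $L_p(x,x')+O(e_p(x,x'))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pairing}]
Part (1) follows from \eqref{global}, \eqref{err} and the lower bound in Lemma \ref{green}.

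For (2), let $Z\ne Z'$. The sum $\sum_vL_v(Z,Z')$ is at most the sum of $\ell(\tx,\tx')$ over the Galois-stable set of pairs of lifts with $\lambda_1\ne\lambda_1'$. There are $O(DD')$ such pairs. Lemma \ref{gcd}, the upper bound in Lemma \ref{green}, \eqref{global} and \eqref{err} give the first inequality, after decreasing $\delta$. For $Z=Z'$ it follows from positivity.

In \eqref{self}, the same argument bounds all the terms of $L_v(y,Z)$ except the one with $t\to0$. The quantity $|d\lambda|\max(1,|\lambda|)/|\lambda(1-\lambda)|$ does not depend on the choice of Legendre parameter, up to a bounded factor at infinity. So the remaining term, together with $\log|\lambda(y)-\lambda(x)|_v$, contributes at most
\[\log\frac{|\lambda(1-\lambda)|_v}{\max(1,|\lambda|_v)},\]
plus $O(1)$ at infinity. Summed over $v$ and over $x\in Z$, this is $-Dh(\lambda)+O(D)=-\frac16Dh+O(D)$. The second inequality follows.
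\end{proof}

\section{Arithmetic bounds}

\subsection{Points of small degree on $X_0(N)$}\label{ss:fricke}

\begin{proposition}\label{fricke}
There is an absolute $A\ge3$ with the following property. Let $x=(E,G)\in Y_0(N)(\Qb)$ be a non-CM point of degree $D$, with $N\ge(2D)^A$. Then for some $\sigma\in\Gal(\Qb/\Q)$ there are isogenies $E^\sigma\to E/G$ and $(E/G)^\sigma\to E$ of degree at most $2D$.
\end{proposition}
\begin{proof}
For large $A$, the level $N$ is large and $D\le N^{\delta/8}$. By \eqref{isog}, $h=h(x)\ge N^{1/3}$. Let $Z$ be the closed point of $x$ and let $z=[Z]$. By Proposition \ref{pairing}(2), $\langle z,z\rangle\ge Dh/7$. Apply Lemma \ref{afe} with $K=N^{\delta/4}$.

On the left side, the term $\nu=1$ is $(1-o(1))\langle z,z\rangle$. For $1<\nu\le N$, apply Proposition \ref{pairing}(2) to the components of $T(\nu)Z$, as \eqref{paz} allows. These terms contribute at least $-O(K^2D^2hN^{-\delta})$. The terms with $\nu>N$ are negligible, by the bound for the norm of $T(\nu)$. So the left side is at least $(1-o(1))\langle z,z\rangle$.

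Let $r(\nu)$ be the multiplicity of $Z$ in $w_NT(\nu)Z$. Apply Proposition \ref{pairing}(1) to the other components. The right side is then at most
\[\langle z,z\rangle\sum_\nu\frac{r(\nu)}\nu+O\bigl(N^\eps D^2h/K\bigr).\]
Hence $\sum r(\nu)/\nu\ge1-o(1)$.

For each of the $D$ conjugates $x^\sigma$, consider the homomorphisms $E^\sigma\to E/G$ that map $G^\sigma$ into $E[N]/G$. They form a group of rank at most one. If it is non-zero and its generator has degree $\nu_\sigma$, then $x^\sigma$ contributes $\zeta(2)/\nu_\sigma$ to the sum. So some $\nu_\sigma$ is at most $2D$. This generator induces an isogeny $(E/G)^\sigma\to E/E[N]\cong E$ of the same degree.
\end{proof}

\begin{corollary}\label{square}
If $Y_0(N)$ has a non-CM point of degree at most $D$, and $M^2\mid N$, then $M<(2D)^A$.
\end{corollary}
\begin{proof}
Suppose not. Let $(E,G)$ be the point, and put $E^{(i)}=E/G_{M^i}$ for $i=0,1,2$. Proposition \ref{fricke} at level $M$ shows that, for $i=1,2$, a conjugate of $E^{(i-1)}$ has an isogeny to $E^{(i)}$ of some degree $\nu_i\le2D$.

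We use the tree of $p$-isogenies, as Elkies does in \cite{Elk04}. The stabilizer in $\Gal(\Qb/\Q)$ of the isogeny class of $E$ acts on this tree with finite orbits, so it fixes a point $o$. The distances from $E^{(i-1)}$ and $E^{(i)}$ to $o$ thus differ by at most $\ord_p\nu_i$. The three curves lie on a geodesic, at consecutive distances $\ord_pM$. So for at least one $i$ the difference equals $\ord_pM$. Hence $M$ divides $\nu_1\nu_2\le4D^2$, a contradiction.
\end{proof}

\subsection{A second relation}
We return to the curve $C$. Say that an exceptional point has \emph{two relations} if \eqref{rel} holds for $(\mathbf a,\mathbf b)$ and for $(\mathbf a',\mathbf b')$, where $\mathbf a,\mathbf a'$ are independent and $\mathbf b,\mathbf b'$ are independent.

\begin{lemma}\label{second}
Consider a sequence of exceptional points with $N\to\infty$ and $D=N^{o(1)}$. We can replace $C$ by a finite cover, and the sections by other finite families of independent sections, so that infinitely many of the points lift to points with two relations.
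\end{lemma}
\begin{proof}
By \eqref{isog}, $h(\bc)$ eventually exceeds every fixed power of $2D$. By Silverman's theorem \cite{Sil83}, independent sections of $E_1$, or of $E_2$, stay independent at points of large height. In particular, both $P$ and $Q$ in \eqref{rel} are non-torsion.

Take $\sigma$ from Proposition \ref{fricke}. We may assume that $\sigma|_k$ is fixed, and we denote conjugation by $\sigma$ with a prime. The point $(\bc,\bc')\in C\times C'$ satisfies
\[\Phi_{\nu_1}(j_1,j_2')=\Phi_{\nu_2}(j_2,j_1')=0,\qquad\nu_1,\nu_2\le2D.\]
Isolated solutions have height $(2D)^{O(1)}$. So $(\bc,\bc')$ lies on an irreducible curve $\Gamma$ of solutions, which dominates both factors.

Either equation bounds the degree of $\Gamma\to C$, which is therefore $O(\min(\psi(\nu_1),\psi(\nu_2)))$. Over the function field of $\Gamma$, the curves $E_1$ and $E_2$ have rational cyclic subgroups of orders $\nu_1$ and $\nu_2$. Since the adelic monodromy is open, the same degree is $\gg\psi(\nu_1)\psi(\nu_2)$. Thus $\nu_1,\nu_2$ are bounded, and we may assume that $\Gamma$ is fixed. Pass to a cover of $\Gamma$ over which there are isogenies $\rho_1:E_2'\to E_1$ and $\rho_2:E_1'\to E_2$ of degrees $\nu_1$ and $\nu_2$.

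At our point we have $P'=\phi'Q'$. Since there is no CM, $\phi\rho_2\phi'=\kappa\rho_1$ for some $\kappa\in\Q$, and $\kappa^2\nu_1=N^2\nu_2$. Hence
\[\kappa\,\rho_1Q'=\phi(\rho_2P')\]
at this point, up to torsion. Suppose that the pair of sections $(\kappa\rho_1Q',\rho_2P')$ equals $r(P,Q)$ modulo torsion, with $r\in\Q$. Taking geometric N\'eron--Tate heights over the cover gives
\[\kappa^2\nu_1\hat h(Q')=r^2\hat h(P),\qquad\nu_2\hat h(P')=r^2\hat h(Q).\]
Moreover $\hat h(P')/\hat h(P)=\hat h(Q')/\hat h(Q)=\theta$, where $\theta$ is the ratio of the degrees of the two projections of $\Gamma$. Multiplying the two equations gives $N\nu_2\theta=r^2$. So the squarefree part of $N$ is bounded. Corollary \ref{square} then gives $N\ll D^{2A}$, which fails for large $N$.

The two relations are therefore independent. As new sections, take bases modulo torsion of the groups generated by the $P_i,\rho_1Q_j'$ and by the $Q_j,\rho_2P_i'$. Clear denominators and torsion in the relations. By Silverman's theorem, no non-trivial combination of the two relations involves only one of the two curves.
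\end{proof}

\subsection{Bounding the degree}
Let $p$ be a large prime and $W=W(\Fb)$. Embed $k$ in $W[1/p]$. We may assume that the completion of $C$, its boundary, the maps $\lambda,\mu$ and the sections have good reduction, and that $\lambda,\mu$ remain separable. On each residue disc fix a parameter $t$, so that the completed local ring is $W[[t]]$. Let $\mathbb K=\Fb(C)$. Let $A_1,A_2\in\mathbb K$ be the Hasse invariants, that is, the Deuring polynomial evaluated at $\lambda$ and $\mu$.

\begin{lemma}\label{hasse}
For $i,j\in\{1,2\}$, the function $A_1^i/A_2^j$ is not a $(p-1)$-th power in $\mathbb K$.
\end{lemma}
\begin{proof}
The Deuring polynomial has $(p-1)/2$ simple roots. So, outside a set $S$ of size bounded independently of $p$, both $A_1$ and $A_2$ have $\gg p$ zeros, all simple, and no poles. If the assertion fails, then $i=j$ and the divisor of $A_1/A_2$ is supported in $S$.

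Fix a non-zero derivation $\partial$ of $k(C)$. Then $A_l$ satisfies the reduction of the Picard--Fuchs equation $\partial^2+\alpha_l\partial+\beta_l$ of $E_l$. Put $y_l=\partial A_l/A_l$. The function $r=y_1-y_2$ has bounded degree, whereas $y_2$ has degree $\gg p$. Subtracting the two Riccati equations gives
\[(2r+\alpha_1-\alpha_2)y_2+\partial r+r^2+\alpha_1r+\beta_1-\beta_2=0.\]
So $2r=\alpha_2-\alpha_1$, and the two functions $\beta_l-\partial\alpha_l/2-\alpha_l^2/4$ agree modulo $p$. They are half the Schwarzian derivatives of $\tau_1$ and $\tau_2$. By Lemma \ref{trans} they differ in characteristic zero, and hence modulo large $p$.
\end{proof}

\begin{lemma}\label{ordinary}
The points $s\in C(\Qb_p)$ of ordinary reduction that satisfy \eqref{rel}, for some isogeny and some $\mathbf b\ne0$, lie in finitely many residue discs. They satisfy $\ord_pt(s)\gg_p1$.
\end{lemma}
\begin{proof}
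Let $G_1,G_2$ be the $p$-divisible groups of the $1$-motives $[\Z^m\to E_1]$ and $[\Z^n\to E_2]$. Over the formal ordinary locus, $G_i$ is an extension of an \'etale group by a multiplicative group $G_i^0$ of height one. Put
\[\mathbb L_i=T_pG_i^{\text{\'et}}\otimes\Hom(G_i^0,\mu_{p^\infty}),\qquad\mathbb L=\mathbb L_1\oplus\mathbb L_2.\]
On the disc of an ordinary point $\bar s$, the extension classes give the Serre--Tate parameters \cite{Kat81}. These form a $\Z_p$-linear map
\[q:\mathbb L_{\bar s}\to1+(p,t)W[[t]].\]
Let $U$ be a connected finite \'etale cover of the formal ordinary locus that trivializes $\mathbb L/p$. The groups $G_i[p]$ attach a $\mu_p$-torsor on $U$ to each $l\in\mathbb L/p$. Zariski locally this torsor is given by a unit $f_l$, which agrees with $q(l)$ modulo $p$-th powers.

\emph{Step 1: the map $l\mapsto d\log f_l\bmod p$ is injective on $\mathbb L/p$.} Let $\mathbb K^s$ be the separable closure of $\mathbb K$. A non-zero element of the kernel in $\mathbb L_1/p$ gives a non-zero point of $G_1[p](\mathbb K^s)$. We have $E_1(\mathbb K^s)[p]=0$, because $dj_1\ne0$. So such a point gives a relation $\sum a_iP_i=pR$ with $\mathbf a\not\equiv0\pmod p$. The point $R\in E_1(\mathbb K^s)$ is unique, hence defined over $\mathbb K$. For large $p$, the height pairing on $E_1(\mathbb K)$ has a denominator independent of $p$, and the $P_i$ have the same Gram matrix as in characteristic zero. Pairing the relation with the $P_i$ shows that $p$ divides a fixed non-zero determinant. This is impossible for large $p$. The same argument applies to $\mathbb L_2/p$.

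The map is equivariant for $\Gal(\mathbb K^s/\mathbb K)$. The composition factors of $\mathbb L_i/p$ are $\epsilon_i$ and $\epsilon_i^2$, where $\epsilon_i$ is the character of $E_i[p]^{\text{\'et}}$. This is the Kummer character of $A_i^{1/(p-1)}$. By Lemma \ref{hasse}, the images of $\mathbb L_1/p$ and $\mathbb L_2/p$ have no common composition factor. So they intersect trivially.

\emph{Step 2: ramification.} Let $G$ be the $p$-divisible group of $[\Z\to E_{2,s}]$, where $1\mapsto Q(s)$. The vector $\mathbf b$ defines a map $\iota:G\to G_{2,s}$. By \eqref{rel}, $\mathbf a$ and $\phi$ define a map $\phi:G\to G_{1,s}$. Let $\chi$ generate $\Hom(G_1^0,\mu_{p^\infty})$. Functoriality of extension classes gives
\[q(\phi y\otimes\chi)(s)=q(\iota y\otimes\chi\phi)(s)\qquad(y\in T_pG^{\text{\'et}}).\]
The map $\iota$ is injective on Tate modules and $\chi\phi\ne0$. So $q(\cdot)(s)$ is trivial on a submodule of $\mathbb L_{\bar s}$ of rank two. On the saturation of this submodule it has finite, hence cyclic, image. The saturation therefore has a basis $l_1,l_2$ with $q(l_1)(s)=1$ and $q(l_2)(s)\in\mu_{p^\infty}$. The vectors $l_1,l_2$ are independent modulo $p$.

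The Weierstrass degree of $q(l_1)-1$ is at most $1+\ord_{\bar s}d\log f_{l_1}$. By Step 1 only finitely many forms occur here, all non-zero. This proves $\ord_pt(s)\gg_p1$. Outside finitely many discs the degree is one, so $s$ is a $W$-point. Then also $q(l_2)(s)=1$. So $f_1=f_{l_1}$ and $f_2=f_{l_2}$ take values at $s$ that are $p$-th powers in $W$.

\emph{Step 3: finitely many discs.} There are finitely many pairs $(l_1,l_2)$ modulo $p$, so we fix one. Shrink $U$ so that it has an \'etale coordinate $x$ and the $f_i$ are units on it. Let $\varphi$ be the Frobenius lift with $\varphi(x)=x^p$, semilinear for the Frobenius $\sigma$ of $W$. Write
\[\partial=d/dx,\qquad g_i=\partial f_i/f_i,\qquad\varphi(f_i)=f_i^p(1+p\alpha_i).\]
The homomorphisms $f\mapsto\varphi(f)(s)$ and $f\mapsto\sigma(f(s))$ agree modulo $p$. So modulo $p^2$ they differ by $p\eta\,(\partial f)(\bar s)^p$, for some $\eta\in\Fb$ independent of $f$. Since $f_i(s)$ is a $p$-th power, $\sigma(f_i(s))\equiv f_i(s)^p\pmod{p^2}$. Hence $\alpha_i(\bar s)=\eta\,g_i(\bar s)^p$, and $\bar s$ is a zero of $\alpha_1g_2^p-\alpha_2g_1^p$.

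Logarithmic differentiation of $\varphi(f_i)$ gives $\partial\alpha_i\equiv x^{p-1}g_i^p-g_i\pmod p$. Thus
\[\partial(\alpha_1g_2^p-\alpha_2g_1^p)\equiv g_1^pg_2-g_1g_2^p\pmod p.\]
This is non-zero, because $g_1,g_2$ are independent over $\mathbb F_p$ by Step 1. So there are finitely many $\bar s$.
\end{proof}

\begin{lemma}\label{ss}
Let $s\in C(\Qb_p)$ have supersingular reduction. If there is a cyclic isogeny $E_{2,s}\to E_{1,s}$ of degree $N$, and $p^v\|N$, then $\ord_pt(s)\gg_pp^{-v}$.
\end{lemma}
\begin{proof}
The prime-to-$p$ part of the kernel extends to a subgroup of $E_2$ over $W[[t]]$. Let $E_3$ be the quotient and $j_3$ its invariant. Then $t(s)$ is a zero of $\Phi_{p^v}(j_1,j_3)\in W[[t]]$. It suffices to show that this series has order $O_p(p^v)$ modulo $p$.

Modulo $p$, the polynomial $\Phi_{p^v}$ is a product of at most $2p^v$ factors $X-Y^{p^i}$ or $X^{p^i}-Y$ with $i\ge0$. We bound the order of each. By the Serre--Tate theorem, a Legendre parameter of $E_3$ is obtained from $\mu$ by an isomorphism of formal discs. So $j_3-j_3(0)$ and $dj_3$ have order $O_p(1)$, as do $j_1-j_1(0)$ and $dj_1$. Differentiating now bounds the order of every factor with $i\ge1$.

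For $i=0$, apply the $(p-1)$-th power of the Kodaira--Spencer map to the square of the Hasse invariant. For a Legendre curve with Hasse invariant $A_E$ this gives
\[\vartheta(E)=A_E^2\,\bigl(d\lambda/\lambda(1-\lambda)\bigr)^{\otimes(p-1)}.\]
It is the pull-back of a fixed rational form on the $j$-line. It is invariant under isogenies of degree prime to $p$, since the Kodaira--Spencer map changes by the degree. So $\vartheta(E_3)=\vartheta(E_2)$, and
\[\ord(j_1-j_3)\le\ord\bigl(\vartheta(E_1)-\vartheta(E_2)\bigr)+O_p(1).\]
By Lemma \ref{hasse} the right side is finite. It does not depend on $s$.
\end{proof}

\begin{proposition}\label{degree}
For every sufficiently large prime $p$, the exceptional points with two relations satisfy $D(\bc)\ll_pp^{2\ord_pN(\bc)}$.
\end{proposition}
\begin{proof}
Let $N=N(\bc)$ and $v=\ord_pN$. We count the conjugates $s\in C(\Qb_p)$ of $\bc$ over $k$. They all satisfy the same two relations $P=\phi Q$ and $P'=\phi Q'$, with $\phi$ depending on $s$. At each $s$ the two elliptic curves have the same reduction type.

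If this type is multiplicative, then $s$ lies in the disc of a common pole of $j_1$ and $j_2$. Center $t$ at this pole. The Tate parameters are $q_i=t^{k_i}\cdot(\text{unit})$, and $q_1(s)^a=q_2(s)^b$ with $ab=N$. So the unit $q_1^{k_2}/q_2^{k_1}\in W[[t]]$ takes at $s$ the value of an $N$-th root of unity. Only $p^v$ of these have the right reduction. The unit is non-constant by Lemma \ref{trans}, hence non-constant modulo large $p$. So there are $O_p(p^v)$ such conjugates.

By Lemmas \ref{ordinary} and \ref{ss}, the other conjugates lie in a fixed finite set of discs and have $\ord_pt(s)\ge1/e$, where $2\le e\ll_pp^v$. Fix one of these discs. A multiple of each section lies in the formal group over $W[[t]]$. So the sections have $p$-adic logarithms with respect to $dX/Y$, which lie in $W[1/p][[t]]$. The logarithms of the $P_i$ and $Q_j$ are $O_p(e)$ on $\ord_pt\ge1/2e$. An isogeny multiplies logarithms by a scalar. Hence every conjugate in the disc is a zero of the one series
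\[F=\log P\,\log Q'-\log P'\,\log Q.\]

This series is non-zero. Indeed, the $p$-adic logarithms satisfy the same inhomogeneous Picard--Fuchs equations as the complex ones. After an embedding $W[1/p]\to\C$, they become complex logarithms plus complex combinations of periods. So they are algebraically independent by Lemma \ref{trans}, and $\mathbf a\otimes\mathbf b'\ne\mathbf a'\otimes\mathbf b$.

The series $F$ lies in the fixed finite-dimensional space spanned by the products $\log P_i\log Q_j$. On this space, truncation at some fixed order is injective. Scale $F$ so that the largest coefficient of its truncation has absolute value $1$. By equivalence of norms, $\sup|F|\ll_pe^2$ on $\ord_pt\ge1/2e$, while $\sup|F|\gg_p1$ on $\ord_pt\ge1/e$. By Jensen's formula, $F$ has $O_p(e\log e)=O_p(p^{2v})$ zeros in the smaller disc.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

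\emph{Curves over $\Qb$.} Case (ii) is contained in \cite[Theorem 1.1]{Fer}. In case (i), normalize $\cC$ to reach the setting of Subsection \ref{ss:unif}, and suppose that there are infinitely many exceptional points. By Proposition \ref{count} they form a sequence with $N\to\infty$ and $D=N^{o(1)}$. By Lemma \ref{second} we may assume that they all have two relations.

Fix $r>4A$ distinct primes $p_1,\dots,p_r$ to which Proposition \ref{degree} applies. That proposition and Corollary \ref{square} give
\[D^r\ll\prod_{i=1}^rp_i^{2\ord_{p_i}N}\ll D^{4A}.\]
So $D$ is bounded.

We now use \cite[Theorem 1.1]{CT13}. It concerns an $\ell$-adic representation of the fundamental group of a curve over a number field whose geometric image has perfect Lie algebra. It states that only finitely many points of bounded degree have Galois image that is not open in the whole image. For $T_\ell E_1\oplus T_\ell E_2$, the geometric image is open in $\SL_2(\Z_\ell)^2$. At a point with isogenous fibers, the Galois image has dimension at most $4$, so it is not open. Our sequence is therefore finite, a contradiction.

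\emph{Curves over $\C$.} Spread $\cC$ out to a smooth irreducible variety $S$ over $\Qb$, fibered in curves and mapping to $E_\lambda^m\times E_\mu^n$. The non-isogeny and independence hypotheses hold on $S$. An exceptional point of $\cC$ lies over a modular curve, so it is algebraic over the function field of the base of the fibration. It therefore spreads out to a prime divisor of $S$ all of whose points are exceptional. Suppose there are infinitely many such divisors.

After shrinking $S$, the map $\pi$ factors as $S\to B'\to B\subseteq Y(2)^2$. Here the first map is surjective and smooth with irreducible fibers, and the second is finite \'etale. Each of our divisors is the full preimage of a prime divisor of $B'$ lying over a modular curve.

We will cut $S$ by general hyperplanes, for maps to projective space with image of dimension at least two. Such a section is irreducible and its fundamental group surjects onto that of $S$ \cite[Theorem 1.1]{FL81}. This preserves non-isogeny. It also preserves independence, because a section whose logarithm has trivial monodromy class is constant up to torsion, by Manin's theorem of the kernel.

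If $\dim B=1$, our divisors are fibers of $S\to B'$. A general curve section of $S$ over $\Qb$ meets all but finitely many of them. This contradicts the theorem over $\Qb$.

If $\dim B=2$, take a general curve $L\subset\mathbb P^1\times\mathbb P^1$ of bidegree $(1,1)$ over $\Qb$. We may choose its four coefficients linearly independent over the maximal solvable extension of $\Q$. Then $L$ has no point whose two coordinates are both cusps or both CM. It meets the closure of every modular curve, and each of its points lies on only finitely many of these. So our divisors contain infinitely many fibers of $S\to B'$ lying above $L$. Replacing $S$ by $\pi^{-1}(L)$ brings us back to the case $\dim B=1$. \qed

\begin{proof}[Proof of Corollary \ref{ZP}]
A curve in a fiber is covered by \cite[Theorem 1.1]{HP16}. Otherwise, up to exchanging the factors, a point on a special subvariety of codimension at least two has one of the following:
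\begin{enumerate}
\item two independent linear relations over $\Z$, each among the $P_i$ or among the $Q_j$;
\item CM in both factors;
\item CM in $E_\lambda$, and a relation among the $P_i$ over its endomorphism ring;
\item an isogeny between the factors, and a linear relation;
\item CM in $E_\lambda$, and a relation among the $Q_j$ over $\Z$.
\end{enumerate}
Finiteness in the first four cases is given by \cite[Theorem 1.1]{BC20}, \cite{And98}, \cite{Bar19} and Theorem \ref{main}, respectively.

In case (5), $\lambda$ is non-constant, since the curve lies in no proper special subvariety. By Siegel's theorem the CM discriminant is $O(D^3)$. So $h(\bc)$ and the coefficients of the quadratic equation of $\tau_1$ are polynomially bounded in $D$. Repeat the proof of Proposition \ref{count}, with this quadratic equation in place of the first equation of \eqref{sys}, and with $\sum b_jz'_j=\xi_1+\xi_2\tau_2$ in place of the second. If $\mu$ is non-constant, Lemma \ref{trans} again gives the contradiction.

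If $\mu$ is constant, apply an isogeny so that some $Q_j$ are constant and the others are independent modulo constants. Every relation involves one of the latter. Their logarithms are algebraically independent over $\C(\tau_1)$ by \cite[\S2.2]{Fer}, and the same contradiction follows.
\end{proof}

\begin{thebibliography}{KuM90}
\small
\bibitem[And89]{And89} Y. Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.
\bibitem[And92]{And92} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, Compos. Math. 82 (1992).
\bibitem[And98]{And98} Y. Andr\'e, Finitude des couples d'invariants modulaires singuliers sur une courbe alg\'ebrique plane non modulaire, J. Reine Angew. Math. 505 (1998).
\bibitem[Bar19]{Bar19} F. Barroero, CM relations in fibered powers of elliptic families, J. Inst. Math. Jussieu 18 (2019).
\bibitem[BC16]{BC16} F. Barroero, L. Capuano, Linear relations in families of powers of elliptic curves, Algebra Number Theory 10 (2016).
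\bibitem[BC17]{BC17} F. Barroero, L. Capuano, Unlikely intersections in products of families of elliptic curves and the multiplicative group, Q. J. Math. 68 (2017).
\bibitem[BC20]{BC20} F. Barroero, L. Capuano, Unlikely intersections in families of abelian varieties and the polynomial Pell equation, Proc. Lond. Math. Soc. 120 (2020).
\bibitem[BB85]{BB85} D. Bertrand, F. Beukers, \'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es, Ann. Sci. \'ENS 18 (1985).
\bibitem[Bom81]{Bom81} E. Bombieri, On $G$-functions, in \emph{Recent progress in analytic number theory}, vol. 2, 1981.
\bibitem[BGS94]{BGS94} J.-B. Bost, H. Gillet, C. Soul\'e, Heights of projective varieties and positive Green forms, J. Amer. Math. Soc. 7 (1994).
\bibitem[Bui96]{Bui96} A. Buium, Geometry of $p$-jets, Duke Math. J. 82 (1996).
\bibitem[CT13]{CT13} A. Cadoret, A. Tamagawa, A uniform open image theorem for $\ell$-adic representations, II, Duke Math. J. 162 (2013).
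\bibitem[Cha89]{Cha89} M. Chardin, Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique, Bull. Soc. Math. France 117 (1989).
\bibitem[Col87]{Col87} R. Coleman, Ramified torsion points on curves, Duke Math. J. 54 (1987).
\bibitem[DO25]{DO25} C. Daw, M. Orr, Zilber--Pink in a product of modular curves assuming multiplicative degeneration, Duke Math. J. 174 (2025).
\bibitem[Del71]{Del71} P. Deligne, Th\'eorie de Hodge, II, Publ. Math. IH\'ES 40 (1971).
\bibitem[DP26]{DP26} N. Dogra, S. Pandit, A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties, arXiv:2608.24474.
\bibitem[Elk04]{Elk04} N. Elkies, On elliptic $K$-curves, in \emph{Modular curves and abelian varieties}, Birkh\"auser, 2004.
\bibitem[Fer24]{Fer} L. Ferrigno, Isogeny relations in products of families of elliptic curves, arXiv:2409.01408.
\bibitem[Fer26]{Fer26} L. Ferrigno, Unlikely intersections with CM abelian varieties in a family and explicit bounds for canonical heights under endomorphisms, arXiv:2601.05919.
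\bibitem[FL81]{FL81} W. Fulton, R. Lazarsfeld, Connectivity and its applications in algebraic geometry, Lecture Notes in Math. 862, 1981.
\bibitem[GR14]{GR14} \'E. Gaudron, G. R\'emond, Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies, Comment. Math. Helv. 89 (2014).
\bibitem[Gro86]{Gro86} B. Gross, Local heights on curves, in \emph{Arithmetic geometry}, Springer, 1986.
\bibitem[Hab10]{Hab10} P. Habegger, Weakly bounded height on modular curves, Acta Math. Vietnam. 35 (2010).
\bibitem[HP12]{HP12} P. Habegger, J. Pila, Some unlikely intersections beyond Andr\'e--Oort, Compos. Math. 148 (2012).
\bibitem[HP16]{HP16} P. Habegger, J. Pila, O-minimality and certain atypical intersections, Ann. Sci. \'ENS 49 (2016).
\bibitem[Kat81]{Kat81} N. Katz, Serre--Tate local moduli, Lecture Notes in Math. 868, 1981.
\bibitem[KM85]{KM85} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton, 1985.
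\bibitem[KL89]{KL89} V. Kolyvagin, D. Logach\"ev, Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties, Algebra i Analiz 1 (1989).
\bibitem[KuM90]{KuM90} S. Kudla, J. Millson, Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables, Publ. Math. IH\'ES 71 (1990).
\bibitem[Mer96]{Mer96} L. Merel, Bornes pour la torsion des courbes elliptiques sur les corps de nombres, Invent. Math. 124 (1996).
\bibitem[Mum65]{Mum65} D. Mumford, A remark on Mordell's conjecture, Amer. J. Math. 87 (1965).
\bibitem[Nor87]{Nor87} M. Nori, On subgroups of $\mathrm{GL}_n(\mathbb F_p)$, Invent. Math. 88 (1987).
\bibitem[OAI26]{OAI} OpenAI, Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$, preprint, 2026, github.com/openai/math.
\bibitem[Pap26]{Pap26} G. Papas, The Zilber--Pink conjecture for curves in $Y(1)^3$, arXiv:2611.39180.
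\bibitem[Par18]{Par18} P. Parent, Heights on squares of modular curves, Algebra Number Theory 12 (2018).
\bibitem[Paz19]{Paz19} F. Pazuki, Modular invariants and isogenies, Int. J. Number Theory 15 (2019).
\bibitem[PS04]{PS04} Y. Peterzil, S. Starchenko, Uniform definability of the Weierstrass $\wp$ functions and generalized tori of dimension one, Selecta Math. 10 (2004).
\bibitem[Ray83]{Ray83} M. Raynaud, Courbes sur une vari\'et\'e ab\'elienne et points de torsion, Invent. Math. 71 (1983).
\bibitem[Sil83]{Sil83} J. Silverman, Heights and the specialization map for families of abelian varieties, J. Reine Angew. Math. 342 (1983).
\bibitem[Smi26]{Smi26} D. J. Smith, Points and their multiples on curves in powers of simple abelian varieties, arXiv:2610.10209.
\bibitem[Zha93]{Zha93} S. Zhang, Admissible pairing on a curve, Invent. Math. 112 (1993).
\end{thebibliography}

\end{document}
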